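\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Fino--Vezzoni conjecture for currents]{The Fino--Vezzoni conjecture for currents and Fujiki's class $\mathcal C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C55 (primary), 32J27, 32U40 (secondary)}
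\keywords{Balanced metrics; pluriclosed currents; Fujiki class; Fino--Vezzoni conjecture}

\begin{abstract}
We prove that a compact complex manifold is bimeromorphic to a K\"ahler manifold if and only if it admits a balanced metric and a pluriclosed $(1,1)$-current dominating a Hermitian metric. The balanced metric may be replaced by a current as well. This extends the recent solutions of the Fino--Vezzoni conjecture, which need a smooth pluriclosed metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Hermitian metric with fundamental form $\omega$ on a complex manifold $M^n$ is \emph{balanced} when $d(\omega^{n-1})=0$ and \emph{pluriclosed} when $\pa\pb\omega=0$. A single metric with both properties is K\"ahler \cite{AI}. Fino and Vezzoni asked what happens when the two properties belong to different metrics.

\begin{conjecture}[Fino--Vezzoni \cite{FV}]
A compact complex manifold with a balanced metric and a pluriclosed metric has a K\"ahler metric.
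\end{conjecture}

Chiose \cite{Chiose} proved this in Fujiki's class $\mathcal C$, the class of compact manifolds bimeromorphic to K\"ahler manifolds. Kwong \cite{Kwong} treated compact quotients of homogeneous spaces with compact isotropy. Chen and Zheng proved the conjecture when the balanced metric has parallel Bismut torsion \cite{CZ1}, and then whenever some Hermitian connection has parallel torsion \cite{CZ2}.

The conjecture is now a theorem. It was proved for $n=3$ by Ren and Tang \cite{RT}, and for all $n$ by Chen and Zheng \cite{CZ3} and, independently, by Conti and Marigliano \cite{CM}. Chen and Zheng \cite{CZ4} went on to show that it suffices for the positive forms in the Aeppli class of a pluriclosed metric to have bounded mass. This also settles the Streets--Tian conjecture.

The proofs in general dimension first show that $M$ is in class $\mathcal C$ and then apply Chiose's theorem. Their hypothesis, however, does not characterize that class. Every manifold in class $\mathcal C$ is balanced \cite{AB}, but by \cite{Chiose} none of the non-K\"ahler ones, such as Hironaka's threefolds, has a pluriclosed metric. We show that a characterization is obtained by allowing singularities.

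Fix a Hermitian form $\omega$. An \emph{SKT current} is a real $(1,1)$-current $\Theta$ with $\pa\pb\Theta=0$ and $\Theta\geq\eps\omega$ for some $\eps>0$. If moreover $d\Theta=0$, it is a \emph{K\"ahler current}. A \emph{balanced current} is a real $(n-1,n-1)$-current $\Xi$ with $d\Xi=0$ and $\Xi\geq\eps\omega^{n-1}$ for some $\eps>0$.

\begin{theorem}\label{thm:main}
For a compact connected complex manifold $M^n$, $n\geq2$, the following are equivalent:
\begin{enumerate}
\item $M$ is in Fujiki's class $\mathcal C$;
\item $M$ admits a balanced metric and an SKT current;
\item $M$ admits a balanced current and an SKT current.
\end{enumerate}
In this case every SKT current on $M$ is Aeppli cohomologous to a K\"ahler current.
\end{theorem}

Nothing is assumed about the singularities of the two currents. When the SKT current is smooth, Chiose's theorem turns (1) into the existence of a K\"ahler metric, and we recover the main theorems of \cite{CZ1,CZ2,CZ3,CM}. Our proof does not use those theorems. By duality, Theorem \ref{thm:main} also gives a criterion which involves only smooth balanced metrics.

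\begin{corollary}\label{cor:mass}
Let $\omega_0$ be a balanced metric on a compact connected complex manifold $M^n$, $n\geq2$. Then $M$ is in class $\mathcal C$ if and only if $\int_M\omega_0\wedge\omega^{n-1}$ is bounded as $\omega$ ranges over the balanced metrics for which $\omega^{n-1}-\omega_0^{n-1}$ is $\pa\pb$-exact.
\end{corollary}

Neither current can be omitted in Theorem \ref{thm:main}, as Hopf surfaces and the Iwasawa manifold show. We do not know whether the strict positivity of $\Theta$ can be weakened to $\Theta\ge 0$ and $\int_M\Theta_{ac}^n>0$. In dimension three, Ren and Tang \cite{RT} weaken balancedness in a different direction, and Theorem \ref{thm:main} does not contain their result.

Let us outline the proof. A K\"ahler current can be made smooth on a modification by means of its local potentials \cite{Dem,DP}. An SKT current has no such potentials, so we stay on $M$. We smooth $\Theta$ by a linear heat flow that preserves pluriclosedness. Positivity is lost, and we restore it by adding $\chi_jh$, where $h$ is a fixed metric and $\chi_j$ is a bounded function built from the Newtonian potential of $\Theta$. The resulting metrics are no longer pluriclosed, but $\chi_j$ is almost superharmonic and tends to zero in $W^{1,2}$. We then maximize a determinant functional and prove two inequalities for the maximizer. In the one for its trace, the main error caused by $\chi_j$ has a favourable sign. In the one for its torsion, the error tends to zero. Suitable truncations of the maximizers then yield closed positive currents, and convexity gives a K\"ahler current.

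The variational part owes much to earlier work. Determinant maximization appears in \cite{Kwong,CZ1}. From \cite{CZ3} we take the use of arbitrary densities, the independence of the extremal value from the density, the weighted inequality for the logarithm of the trace, and the idea of making the density proportional to the trace. From \cite{CM} we take the negative power of the determinant, the pointwise upper bound, the absorption of a cutoff in the determinant, and the choice of the density by a fixed point argument. A final convexity step is used in \cite{CZ4}, and arguments of that type go back to \cite{Lamari,Popovici}. The new ingredients are the regularization in Section \ref{sec:reg} and the control of its errors. We also use the same heat flow to obtain Sobolev regularity, and a linear elliptic equation to choose the density.

\section{Preliminaries}

Let $M^n$ be compact and connected, $n\geq2$, and fix a Gauduchon metric $h$ \cite{Gau}. Integrals are taken against its volume form, normalized to have mass one. The operator $\Delta=h^{k\bar\ell}\pa_k\pa_{\bar\ell}$ then satisfies $\int\Delta f=0$ for all $f$. We identify real $(1,1)$-forms with Hermitian tensors $A=(A_{i\bar j})$. Traces, determinants, norms and inner products refer to $h$, unless a subscript names another metric.

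For a Hermitian tensor $Z=(Z^{i\bar j})$, put $Z\cdot A=Z^{i\bar j}A_{i\bar j}$ and $\tr Z=Z\cdot h$. Put also $(\dv Z)^i=H^{-1}\pa_{\bar j}(HZ^{i\bar j})$, where $H$ is the determinant of the matrix $(h_{i\bar j})$. For a $(1,0)$-form $a$, let $(\Pi a)_{i\bar j}=\pa_{\bar j}a_i+\pa_i\overline{a_j}$. Then
\begin{equation}\label{eq:div}
\int Z\cdot\Pi a=-2\re\int a_i(\dv Z)^i .
\end{equation}
The space $\cE=\{\Pi a: a\text{ smooth}\}$ consists of the $(1,1)$-parts of the smooth real exact $2$-forms. Its elements are pluriclosed, and closed $(n-1,n-1)$-currents vanish on it.

Let $\nabla$ be the Chern connection of $h$, with $\nabla_k\pa_i=\Gamma^q_{ki}\pa_q$. We use the transposed connection on $T^{1,0}M$, given by $D_k\pa_i=\Gamma^q_{ik}\pa_q$ and $D_{\bar\ell}\pa_i=0$. Set
\[
\Box A=\tfrac12h^{k\bar\ell}(D_kD_{\bar\ell}+D_{\bar\ell}D_k)A,\qquad
b(A)_i=h^{k\bar\ell}D_kA_{i\bar\ell},\qquad
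T(A)_{ki\bar j}=\pa_kA_{i\bar j}-\pa_iA_{k\bar j}.
\]
If $A>0$ has eigenvalues $\lambda_i$, put $Q(A)=\sum_{i,j,k}|D_kA_{i\bar j}|^2/(\lambda_i\lambda_j)$ in an $h$-unitary eigenframe. With $\tau_k=\Gamma^i_{ki}-\Gamma^i_{ik}$ we have
\begin{equation}\label{eq:logdet}
A^{-1}\cdot D_kA=\pa_k\log\det A+\tau_k,\qquad
A^{-1}\cdot\Box A=\Delta\log\det A+Q(A)+O(1).
\end{equation}

\begin{lemma}\label{lem:W}
There is a smooth bundle endomorphism $K$ such that the operator $\cL=\Box-K$ satisfies
\[
\cL A=\Pi\big(b(A)-\tfrac12\pa\tr A\big)
\]
for every real $(1,1)$-current $A$ with $\pa\pb A=0$.
\end{lemma}

\begin{proof}
Write $T=T(A)$ and $b=b(A)$. We have $T_{ki\bar j}=D_kA_{i\bar j}-\nabla_iA_{k\bar j}$. Pluriclosedness says that $\pa_{\bar\ell}T_{ki\bar j}=\pa_{\bar j}T_{ki\bar\ell}$, or equivalently $D_{\bar\ell}T_{ki\bar j}=\nabla_{\bar j}T_{ki\bar\ell}$. Contraction with $h^{k\bar\ell}$ gives
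\[
h^{k\bar\ell}D_{\bar\ell}D_kA_{i\bar j}-h^{k\bar\ell}D_{\bar\ell}\nabla_iA_{k\bar j}=\pa_{\bar j}(b_i-\pa_i\tr A).
\]
Commuting $D_{\bar\ell}$ with $D_k$ or with $\nabla_i$ produces only terms of order zero in $A$. Up to such terms, the left side is $(\Box A)_{i\bar j}-\pa_i\overline{b_j}$.
\end{proof}

\begin{lemma}\label{lem:heat}
The semigroup $e^{t\Box}$ preserves semipositivity, and $e^{t\cL}$ preserves $\cE$. If $\pa\pb\Theta=0$, then the smooth forms $e^{t\cL}\Theta$, $t>0$, are pluriclosed and differ from one another by elements of $\cE$.
\end{lemma}

\begin{proof}
Suppose that $A\geq0$ has a null vector $X$ at a point. Extend $X$ so that $DX=0$ there. At that point $(\Box A)(X,\bar X)=\Delta(A(X,\bar X))\geq0$, so the first claim follows from the maximum principle for tensors.

Next, put
\[
Pa=b(\Pi a)-\tfrac12\pa\tr\Pi a+\sqrt{-1}\,\pa\operatorname{Im}(h^{k\bar\ell}\pa_{\bar\ell}a_k).
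\]
The last term is killed by $\Pi$, so $\cL\Pi=\Pi P$ by Lemma \ref{lem:W}. The second order part of $P$ is $\Delta$. Uniqueness for linear parabolic systems gives $e^{t\cL}\Pi=\Pi e^{tP}$, on forms and hence on currents. Finally, $\cL\Theta=\Pi a$ for a current $a$, so $\pa_te^{t\cL}\Theta=\Pi e^{tP}a$ for $t>0$. This proves the remaining claims.
\end{proof}

\section{Regularization of the SKT current}\label{sec:reg}

From here until the proof of (3)$\Rightarrow$(1) is complete, $\Theta$ is an SKT current and $\Xi$ is a balanced current. We scale them so that $\Theta\geq2h$ and $\Xi(A)\geq\int\tr A$ for continuous $A\geq0$. Constants $C_n$ depend only on $n$. Constants $C$, and those implicit in $O(\cdot)$, may also depend on $h,\Theta,\Xi$ and on the exponent $p=p(n)$ introduced in Section \ref{sec:max}. Further dependence is shown by subscripts.

\begin{proposition}\label{prop:reg}
There are a constant $C_1$, smooth pluriclosed forms $\theta_j\in\theta_1+\cE$, and smooth functions $\chi_j$ such that
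\[
\theta_j+\chi_jh\geq h,\qquad 0\leq\chi_j\leq C_1,\qquad
\Delta\chi_j\leq\chi_j-\frac{|\pa\chi_j|^2}{C_1},\qquad \chi_j\to0\ \text{ in }W^{1,2}.
\]
\end{proposition}

\begin{proof}
Let $\sigma$ be the measure $\tr\Theta$, and put $\nu(x,s)=s^{2-2n}\sigma(B(x,s))$. For a positive $\pa\pb$-closed current, the Euclidean version of this ratio is nondecreasing in $s$ \cite{Skoda}. Using finitely many charts, we get
\begin{equation}\label{eq:skoda}
\nu\leq C,\qquad \nu(x,s)\leq C\nu(x,s')\quad\text{for }0<s\leq s'\leq1 .
\end{equation}

The operators $\cL$ and $\Box$ differ by a term of order zero, so their heat kernel expansions have the same leading term \cite[Theorems 2.26 and 2.30]{BGV}. For small $t$, the two kernels therefore differ by at most $Ct^{1-n}e^{-d(x,y)^2/Ct}+Ct$. By Lemma \ref{lem:heat}, $e^{t\Box}\Theta\geq2e^{t\Box}h\geq h$ for small $t$. Hence $e^{t\cL}\Theta\geq(1-\ell_t)h$, where
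\[
\ell_t(x)=Ct+Ct^{1-n}\int e^{-d(x,y)^2/Ct}\,d\sigma(y)
\leq Ct+C\int_0^\infty\nu(x,s\sqrt t)\,s^{2n-1}e^{-s^2/C}\,ds .
\]
Split the last integral at $s=t^{-1/4}$ and use \eqref{eq:skoda}. Uniformly in $x$ as $t\to0$, we obtain
\begin{equation}\label{eq:loss}
\ell_t\leq C,\qquad \ell_t(x)\leq C\nu(x,t^{1/4})+o(1).
\end{equation}

For $s>0$ put $U_s=\int_s^\infty e^{-t}e^{t\Delta}\sigma\,dt$. These functions are smooth and positive, and they satisfy $\Delta U_s\leq U_s$ and $\int U_s\leq\sigma(M)$. As $s\downarrow0$, they increase to a function $U\geq1/C$. The expansion of the scalar heat kernel gives $(e^{t\Delta}\sigma)(x)\geq\nu(x,\sqrt t)/(Ct)$ for small $t$. Together with \eqref{eq:skoda}, this yields
\[
U(x)\geq C^{-1}|\log t|\,\nu(x,t^{1/4})
\]
for small $t$. By \eqref{eq:loss}, we can thus choose $t_j$ with $\ell_{t_j}<U/j$ everywhere. Since $\ell_{t_j}$ is continuous and $M$ is compact, there is $s_j>0$ such that $y_j:=U_{s_j}/j\geq\ell_{t_j}$.

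Take $C_1=1+\sup_j\max\ell_{t_j}$, and set $\theta_j=e^{t_j\cL}\Theta$ and $\chi_j=C_1y_j/(1+y_j)$. Then $\ell_{t_j}\leq\chi_j\leq C_1$, and
\[
\Delta\chi_j=\frac{C_1\Delta y_j}{(1+y_j)^2}-\frac{2C_1|\pa y_j|^2}{(1+y_j)^3}\leq\chi_j-\frac{|\pa\chi_j|^2}{C_1}.
\]
Integration gives $\int|\pa\chi_j|^2\leq C_1\int\chi_j\leq C/j$. The assertions about $\theta_j$ follow from Lemma \ref{lem:heat}.
\end{proof}

Put $G_j=\theta_j+\chi_jh$ and $\cA_j=\{A\in G_j+\cE:A>0\}$. Since $\chi_j\leq C_1$,
\begin{equation}\label{eq:mass}
\int\tr A\leq\Xi(A)\leq\Lambda:=\Xi(\theta_1)+C_1\Xi(h)\qquad\text{for all $j$ and all }A\in\cA_j .
\end{equation}
This is our only use of the balanced current.

\section{Determinant maximization}\label{sec:max}

Fix an exponent $p\geq4n$, large in terms of $n$. For a positive tensor $A$ and a positive function $w$, called the density, write
\[
u=\log\frac{\det A}{w},\qquad \rho=we^{-pu},\qquad Y=\rho A^{-1},\qquad J_w(A)=\int\rho,\qquad m_j(w)=\inf_{\cA_j}J_w .
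\]
Let $S_0\geq e^4$ be a constant, large in terms of $h$ and $C_1$, and put
\[
S=S_0+\tr A,\qquad r=\log S,\qquad c=c(S)=\frac{1-1/r}{S}.
\]
The function $c(S)$ is decreasing, and $S_0c\leq1$. Given a smooth function $w_0>0$, we consider two types of density:
\begin{itemize}
\item[(I)] $w=w_0$;
\item[(II)] $w=w_0e^v$, where $v-\eps\Delta v=-\log(S_0c(S))$ for a given $\eps>0$.
\end{itemize}
A density of type (II) depends on the unknown tensor $A$.

\begin{proposition}\label{prop:max}
Fix $w_0$, $S_0$, the type, and $\eps$ in case {\rm(II)}. There is a constant $R$ with the following property. For each $j$ and all sufficiently large $L$, there are a tensor $A\in W^{1,2}$, with $0<A\leq Lh$ almost everywhere, and a density $w\in W^{2,2}$ of the given type, such that:
\begin{enumerate}
\item[(a)] $\pa\pb(A-\chi_jh)=0$, $\int\tr A\leq\Lambda$, $\int\rho\leq R$, $\|\log w\|_{C^1}\leq R$, and $|\Delta\log w|\leq Rr$;
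\item[(b)] $\int\tr Y\leq n\int\rho$, $\int\rho\,(Q(A)+|\pa u|^2)\leq CL\int\rho$, and $\int\rho|A^{-1}|^3<\infty$;
\item[(c)] $Y\in W^{1,1}$, and $\dv Y=0$ almost everywhere on $\{S\leq L/2\}$;
\item[(d)] $J_{w'}(A)\geq m_j(w')$ and $J_{w'}(\frac{A+h}2)\geq m_j(w')$ for every continuous $w'>0$. In case {\rm(I)} we also have $J_w(A)\leq m_j(w)+1/j$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $j$ from $G_j,\theta_j,\chi_j$. Take $L$ so large that $G\leq Lh/2$ and $|\cL(\chi h)|\leq L$.

\emph{Step 1: a penalized problem.} Put $A'=h-A/L$ and $z=\log\det A'$. The function $\Phi(z)=(e^{-pz/3}-4^{np/3})_+^3$ is $C^2$, convex and nonincreasing, and it vanishes for $z\geq-n\log4$. In particular, $\Phi(z)=\Phi'(z)=0$ where $A\leq Lh/2$. As $z\to-\infty$, each of $\Phi,|\Phi'|,\Phi''$ is comparable to $e^{-pz}$.

Let $\|\cdot\|$ be a Hilbert norm on $W^{n+3,2}\subset C^2$, and let $\overline\cE$ be the closure of $\cE$ for this norm. For $0<\delta<1$ and continuous $w>0$, we minimize the strictly convex functional
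\[
F(A)=\frac1pJ_w(A)+\int\Phi(z)+\delta\|A-G\|^2
\qquad\text{over }A\in G+\overline\cE,\quad 0<A<Lh .
\]
A minimizing sequence has a subsequence that converges weakly, and hence in $C^1$. By Fatou's lemma, $(\det A)^{-p}$ and $(\det A')^{-p}$ are integrable for the limit $A$. The two determinants are Lipschitz and $p\geq2n$, so neither has a zero. Thus a minimizer exists, and it is unique. The same compactness shows that it depends continuously, in $C^1$, on $w\in C^0$. It is a uniform limit of elements of $\cA_j$, so it satisfies \eqref{eq:mass}.

\emph{Step 2: the density.} In case (II), send $v$ to $(1-\eps\Delta)^{-1}(-\log(S_0c(S)))$, where $S$ is computed from the minimizer for $w_0e^v$. This map is continuous and compact on $C^0$. By the maximum principle, it preserves the set $\{0\leq v\leq-\log(S_0c(S_0+nL))\}$. Schauder's theorem gives a fixed point $v$, which is of class $C^2$.

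We have $0\leq-\log(S_0c)\leq r$ and $\int e^r\leq S_0+\Lambda$. So $v$ is bounded in $W^{2,q}$ for each $q<\infty$, independently of $j,L,\delta$. Hence $\|\log w\|_{C^1}\leq R$ and $|\Delta\log w|\leq Rr$ for a suitable $R$. This is also true in case (I). In both cases $\int\rho\leq pF(G)\leq\int w^{p+1}\leq R$, after enlarging $R$.

\emph{Step 3: two variations.} Put $Y'=|\Phi'(z)|(Lh-A)^{-1}$. The Euler--Lagrange equation is
\begin{equation}\label{eq:EL}
\int(Y-Y')\cdot B=2\delta\,(A-G,B)_{W^{n+3,2}}\qquad\text{for }B\in\overline\cE .
\end{equation}
Where $\Phi'\neq0$ we have $\tr(A')^{-1}\geq ne^{-z/n}\geq4n$. Thus $n|\Phi'|\leq\frac L4\tr Y'$ everywhere, and
\[
Y'\cdot(A-G)=Y'\cdot(Lh-G)-n|\Phi'|\geq\tfrac L4\tr Y'.
\]
Taking $B=A-G$ in \eqref{eq:EL} and using $G\geq h$, we find
\begin{equation}\label{eq:first}
\int\tr Y+\frac L4\int\tr Y'+2\delta\|A-G\|^2\leq n\int\rho .
\end{equation}

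Next consider $A_t=G+e^{t\cL}(A-G)+t\cL\theta$. By Lemmas \ref{lem:W} and \ref{lem:heat}, $A_t\in G+\overline\cE$. The path is differentiable in $C^0$ at $t=0$, with derivative $\cL(A-\chi h)$. G\aa rding's inequality gives $\|A_t-G\|\leq e^{Ct}\|A-G\|+C_jt$. Since $F(A_t)\geq F(A)$ for small $t>0$, we conclude from \eqref{eq:first} that
\[
\int(Y-Y')\cdot\cL(A-\chi h)\leq C\int\rho+C_j\delta .
\]
Now $\cL(A-\chi h)=\Box A+O(L)=-L\Box A'+O(L)$. So \eqref{eq:logdet} and \eqref{eq:first} give
\[
\int\rho\,\big(\Delta u+\Delta\log w+Q(A)\big)+\int|\Phi'|\big(\Delta z+Q(A')\big)\leq CL\int\rho+C_j\delta .
\]
The identity $\int\Delta\Phi(z)=0$ means that $\int|\Phi'|\Delta z=\int\Phi''|\pa z|^2$. Integration by parts gives $\int\rho\Delta u\geq\int\rho|\pa u|^2-C_R\int\rho$. Also $|\Delta\log w|\leq R\log(S_0+nL)$. For large $L$ we therefore have
\begin{equation}\label{eq:second}
\int\rho\,\big(Q(A)+|\pa u|^2\big)+\int\big(|\Phi'|Q(A')+\Phi''|\pa z|^2\big)\leq CL\int\rho+C_j\delta .
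\end{equation}

\emph{Step 4: the limit $\delta\to0$.} In this step, constants may depend on everything except $\delta$. As $A\leq Lh$, the function $\rho$ has a positive lower bound. By \eqref{eq:second}, $A$, $u$, $\rho^{1/2}$ and $\max(e^{-pz/2},C)$ are bounded in $W^{1,2}$. Hence $\rho$ and $e^{-pz}$ are bounded in $L^{n/(n-1)}$.

We have $|A^{-1}|\leq C\rho^{1/p}$, $|(A')^{-1}|\leq Ce^{-z}$ and $p>3(n-1)$. So $\rho|A^{-1}|^3$ and $e^{-(p+2)z}$ are bounded in $L^q$ for some $q>1$. Moreover,
\[
|DY|\leq C\rho|A^{-1}|\big(1+|\pa u|+Q(A)^{1/2}\big),\qquad
|DY'|\leq Ce^{-z}\big(\Phi''|\pa z|+|\Phi'|Q(A')^{1/2}\big).
\]
By \eqref{eq:second} and H\"older's inequality, $Y$ and $Y'$ are bounded in $W^{1,q}$ for some $q>1$.

Pass to a sequence $\delta\to0$ along which $A$ converges almost everywhere and weakly in $W^{1,2}$, and $w$ converges in $C^1$. Then $(\det A)^{-p}$ converges in $L^1$, and the equation in (II) passes to the limit. Properties (a) and (b) follow by lower semicontinuity. For smooth $B$, the right side of \eqref{eq:EL} tends to zero by \eqref{eq:first}. Thus $\dv(Y-Y')=0$ in the limit. On $\{S\leq L/2\}$ the Sobolev tensor $Y'$ vanishes, and so do its derivatives almost everywhere. This proves (c).

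The first two inequalities in (d) hold before the limit, since $\frac{A+h}2\leq\frac{A+G}2$ and $J_{w'}$ is decreasing. They persist in the limit. For the last one, choose $B\in\cA_j$ with $J_w(B)\leq m_j(w)+1/j$, take $L$ so large that $B\leq Lh/2$, and use $F(A)\leq F(B)$.
\end{proof}

\section{The torsion and trace inequalities}

In this section $A$ and $w$ are given by Proposition \ref{prop:max}. We write $\chi=\chi_j$, $T=T(A)$, $b=b(A)$, $Q=Q(A)$ and $T^0=T(\chi h)$, and we take $L\geq\max|\pa\chi|^2$. Since $A$ may degenerate, we use the cutoff functions
\[
\zeta_N=\min\{1,(Ne^u-N^{-2})_+\},\qquad N\geq1 .
\]
They satisfy $|\pa\zeta_N|\leq(\zeta_N+N^{-2})|\pa u|$, and they vanish where $e^u\leq N^{-3}$. On the set where $S\leq S_1$ and $e^u>N^{-3}$, we have $|A^{-1}|\leq C_{R,S_1}N^3$. Hence
\begin{equation}\label{eq:zeta}
|\pa\zeta_N|_A^2\leq2\zeta_N^2|\pa u|_A^2+C_{R,S_1}N^{-1}|\pa u|^2\qquad\text{on }\{S\leq S_1\}.
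\end{equation}
The test tensors below contain the factor $\zeta_N$, which puts them in $W^{1,2}\cap L^\infty$.

\begin{lemma}\label{lem:torsion}
Let $\xi$ be a Lipschitz function of $S$ which vanishes for $S\geq S_1$, where $S_1\leq L/2$. Then
\[
\int\xi^2\zeta_N^2\rho\,\big(|T|_A^2+p^2|\pa u|_A^2\big)
\leq C_n\int\zeta_N^2\rho\,\big(|\pa\xi|_A^2+\xi^2|T^0|_A^2\big)+\frac{C_{R,S_1}}N\int\xi^2\rho|\pa u|^2 .
\]
\end{lemma}

\begin{proof}
Expanding the equation $\dv Y=0$ gives, on $\{S\leq L/2\}$,
\[
A^{k\bar\ell}T_{ki\bar\ell}=\pa_i\log\frac{\rho}{\det A}=-(p+1)\pa_iu .
\]
So $p^2|\pa u|_A^2\leq n|T|_A^2$ there. Put $\zeta=\xi\zeta_N$, and test $\pa\pb(A-\chi h)=0$ against the form $\zeta^2e^{-(p+1)u}A^{n-2}$. The result is
\[
\int(T-T^0)_{ki\bar j}\,H^{-1}\pa_{\bar\ell}\big(\zeta^2H\rho A^{k\bar\ell}A^{i\bar j}\big)=0 .
\]
Use $\dv Y=0$, the formula $\pa_{\bar\ell}A^{i\bar j}=-A^{i\bar q}A^{m\bar j}\pa_{\bar\ell}A_{m\bar q}$, and the skew-symmetry in $k,i$. The identity becomes
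\[
\frac12\int\zeta^2\rho\,\langle T-T^0,T\rangle_A=2\int\zeta\rho\,A^{k\bar\ell}A^{i\bar j}(T-T^0)_{ki\bar j}\,\pa_{\bar\ell}\zeta .
\]
By the Cauchy--Schwarz inequality,
\[
\int\zeta^2\rho\,\big(|T|_A^2+p^2|\pa u|_A^2\big)\leq C_n\int\rho\,\big(|\pa\zeta|_A^2+\zeta^2|T^0|_A^2\big).
\]
Insert \eqref{eq:zeta}. Since $p$ is large in terms of $n$, the term containing $\zeta^2|\pa u|_A^2$ is absorbed by the left side.
\end{proof}

At a point where $h=I$ and $A=\operatorname{diag}(\lambda_i)$, put
\[
X_{ki}=\frac{D_kA_{i\bar i}}{\lambda_i},\qquad
Q_1=\sum_{i,k}\frac{|D_kA_{i\bar k}|^2}{\lambda_i\lambda_k},\qquad
Q_2=\sum_{i\neq k}|X_{ki}|^2 .
\]
The sums $Q_1$ and $Q_2$ consist of different terms of $Q$. We claim that
\begin{equation}\label{eq:pointwise}
Q_1+Q_2\leq Q,\qquad |b|_A^2\leq SQ_1,\qquad |\pa r|\leq C_n\big(Q_2^{1/2}+|\pa u|\big)+C_R .
\end{equation}
The second inequality is Cauchy--Schwarz applied to $b_i=\sum_kD_kA_{i\bar k}$. For the third, note that $\pa_kS=\sum_i\lambda_iX_{ki}+O(S)$. Then eliminate $X_{kk}$ by the relation $\sum_iX_{ki}=\pa_ku+\pa_k\log w+\tau_k$ from \eqref{eq:logdet}.

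Finally, let $\beta=n\pa\chi-2b(\chi h)$, so that $|\beta|\leq C(1+|\pa\chi|)$.

\begin{lemma}\label{lem:trace}
The integral $\int_{\{S<L/2\}}\rho|\pa S|_A^2$ is finite. If $\varphi\geq0$ is a Lipschitz function of $S$ which vanishes for $S\geq L/2$, then
\begin{multline}\label{eq:trace}
\int\varphi\rho\,\big(Q+p|\pa u|^2\big)+\frac1{2C_1}\int\varphi|\pa\chi|^2\tr Y
+\re\int\rho\,\big(\langle2b+\beta-\pa S,\pa\varphi\rangle_A-\langle\pa u,\pa\varphi\rangle\big)\\
\leq\int\varphi\,\big(CS\tr Y-\rho\Delta\log w+C_R\,\rho|\pa u|\big).
\end{multline}
\end{lemma}

\begin{proof}
We first prove \eqref{eq:trace} when $\varphi$ is such a function multiplied by $\zeta_N^2$. Lemma \ref{lem:W}, applied to $A-\chi h$, gives
\[
\Box A-\tfrac12\Pi(2b+\beta-\pa S)=\Box(\chi h)+K(A-\chi h).
\]
We have $\Box(\chi h)=(\Delta\chi)h+O(\chi+|\pa\chi|)$. So by Proposition \ref{prop:reg}, the right side is at most $(CS-|\pa\chi|^2/2C_1)h$.

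Pair this inequality with $Z=\varphi Y\in W^{1,2}$. Since $(\dv Z)^i=Y^{i\bar j}\pa_{\bar j}\varphi$, formula \eqref{eq:div} shows that the term with $\Pi$ contributes $\re\int\rho\langle2b+\beta-\pa S,\pa\varphi\rangle_A$. By the first identity in \eqref{eq:logdet}, the pairing of $Z$ with $\Box A$ is
\[
\int\varphi\rho\,Q-\re\int(\pa_ku+\pa_k\log w+\tau_k)\big(\dv(\varphi\rho h^{-1})\big)^k .
\]
Integrate the terms with $\log w$ and $\tau$ by parts, and use $\pa\rho=\rho(\pa\log w-p\,\pa u)$ in the other term. The pairing is then at least
\[
\int\varphi\rho\,\big(Q+p|\pa u|^2+\Delta\log w-C-C_R|\pa u|\big)-\re\int\rho\langle\pa u,\pa\varphi\rangle .
\]
As $\rho\leq S\tr Y$, this proves \eqref{eq:trace} for these $\varphi$.

It remains to remove the cutoff. In the rest of the proof, $C$ may depend on everything except $N$. Put $\xi=(L/2-S)_+$, and consider the finite quantities
\[
I_N=\int_{\{S<L/2\}}\zeta_N^2\rho|\pa S|_A^2,\qquad I_N'=\int\xi^2\rho|\pa\zeta_N|_A^2 .
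\]
By Proposition \ref{prop:max}(b) and \eqref{eq:pointwise}, the functions $\rho|T^0|_A^2$, $\rho|2b+\beta|_A^2$, $\rho|\pa u|^2$ and $\rho|\pa S|^2$ are integrable. Lemma \ref{lem:torsion} and \eqref{eq:zeta} therefore give $I_N'\leq C_np^{-2}I_N+C$. On the other hand, \eqref{eq:trace} with $\varphi=\xi\zeta_N^2$ gives
\[
I_N\leq2\sqrt{I_NI_N'}+C\big(1+\sqrt{I_N}+\sqrt{I_N'}\big).
\]
Since $p$ is large, $I_N$ is bounded. This proves the first assertion, and Lemma \ref{lem:torsion} then shows that $\int\xi^2\rho|\pa u|_A^2<\infty$.

A function $\varphi$ as in the statement satisfies $\varphi\leq C\xi$. Moreover $|\pa\zeta_N|_A\leq2|\pa u|_A$, and $\zeta_N=1$ where $Ne^u>2$. So we can apply \eqref{eq:trace} to $\varphi\zeta_N^2$ and let $N\to\infty$ by dominated convergence.
\end{proof}

The next estimate is uniform in $j$ and $L$.

\begin{proposition}\label{prop:key}
With $\varphi=(c(S)-c(L/2))_+$, we have
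\[
\int_{\{S<L/2\}}\rho\Big(\frac{|\pa r|_A^2}{4r^2}+\frac{Q}{2Sr^2}+c|\pa u|^2\Big)
\leq C\int\rho-\int\varphi\rho\,\Delta\log w+C_R\int_{\{S<L/2\}}c\rho|\pa u| .
\]
In particular, the left side is at most $C_R$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:trace} to $\varphi$. As $\varphi S\leq1$, we have $\int\varphi S\tr Y\leq n\int\rho$. On $\{S<L/2\}$ we have $c-\varphi\leq2/L$. By Proposition \ref{prop:max}(b), we may therefore replace $\varphi$ by $c$ on this set in the first two integrals of \eqref{eq:trace}, at the cost of $C\int\rho$.

Put $\gamma=1-r^{-1}-r^{-2}$. Then $c=(\gamma+r^{-2})/S$, and $\pa\varphi=-\gamma\,\pa r/S$ on $\{S<L/2\}$. The integrand on the left of \eqref{eq:trace}, divided by $\rho$, becomes
\[
c\big(Q+p|\pa u|^2\big)+\frac{c|\pa\chi|^2}{2C_1}\tr A^{-1}
+\gamma|\pa r|_A^2-\frac\gamma S\re\langle2b+\beta,\pa r\rangle_A+\frac\gamma S\re\langle\pa u,\pa r\rangle .
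\]
By \eqref{eq:pointwise},
\[
cQ\geq\frac Q{2Sr^2}+\Big(\gamma+\frac1{2r^2}\Big)\frac{|b|_A^2}{S^2}+\frac\gamma SQ_2 .
\]
Completing the square, and using $r\geq4$, we get
\[
\Big(\gamma+\frac1{2r^2}\Big)\frac{|b|_A^2}{S^2}-\frac{2\gamma}S\re\langle b,\pa r\rangle_A+\gamma|\pa r|_A^2\geq\frac{|\pa r|_A^2}{3r^2}.
\]
Since $S_0$ is large, the term with $\beta$ satisfies
\[
\frac\gamma S|\beta|_A|\pa r|_A\leq\frac{|\pa r|_A^2}{12r^2}+\frac{3r^2}{S^2}|\beta|^2\tr A^{-1}
\le\frac{|\pa r|_A^2}{12r^2}+\Big(1+\frac{c|\pa\chi|^2}{2C_1}\Big)\tr A^{-1}.
\]
Finally, \eqref{eq:pointwise} gives
\[
\frac\gamma S|\pa u||\pa r|\leq\frac\gamma SQ_2+c\,\big(C_n|\pa u|^2+C_R|\pa u|\big).
\]
For $p\geq C_n+1$, these estimates and $\int\tr Y\leq n\int\rho$ prove the inequality. The last assertion follows from $|\varphi\Delta\log w|\leq R$, $\int\rho\leq R$, and Young's inequality.
\end{proof}

\section{Passing to the limit}

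By \eqref{eq:mass}, Jensen's inequality and $G_j\geq h$, we have
\[
(\min w)^{p+1}(\Lambda/n)^{-np}\leq m_j(w)\leq\int w^{p+1}.
\]
Also $|\log m_j(w)-\log m_j(w')|\leq(p+1)\|\log(w/w')\|_\infty$. We may thus pass to a subsequence, once and for all, such that $m(w)=\lim m_j(w)>0$ exists for every continuous $w>0$.

For large $k$ we shall use the cutoff function
\[
\xi_k(S)=\min\big\{1,(2-k^{-1}\log r)_+\big\},\qquad\text{for which }\ |\pa\xi_k|_A\leq\frac{|\pa r|_A}{kr}.
\]

\begin{proposition}\label{prop:limit}
Fix the data of Proposition \ref{prop:max}, and let $(A_j,w_j)$ be given by it, with sufficiently large $L_j\to\infty$. Along a subsequence, $w_j\to w$ uniformly and $A_j\to A$ almost everywhere, and the following hold.
\begin{enumerate}
\item[(a)] $\det A=Vw$ for a constant $V>0$, and $\rho_j\to V^{-p}w$ in $L^1$.
\item[(b)] $\int\tr A\leq\Lambda$ and $\int w\tr A^{-1}\leq n\int w$.
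\item[(c)] The number $E=C\int w-\lim_j\int c(S_j)w_j\Delta\log w_j$ is nonnegative, and the mass of the current $\pa(\xi_k(S)A)$ is at most
\[
\frac{C\sqrt E}k\Big(\int_{\{\log r\leq2k\}}\frac Sw\det(A+h)\Big)^{1/2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The convergence of $w_j$ follows from the Arzel\`a--Ascoli theorem. On the set $\{\log r_j\leq2k\}$, the function $\rho_j$ is bounded below and $|DA_j|^2\leq C_kQ(A_j)$. So by Proposition \ref{prop:key}, $\xi_k(S_j)A_j$ is bounded in $W^{1,2}$ for each $k$. Since $\int S_j\leq S_0+\Lambda$, Rellich's theorem gives a subsequence for which $A_j$ converges almost everywhere.

We have $\tr Y_j\geq n\rho_j(\det A_j)^{-1/n}\geq C_R^{-1}\rho_j^{1+1/(np)}$. Hence the functions $\rho_j$ are uniformly integrable. In particular, $A>0$ almost everywhere, $u_j$ converges almost everywhere to a finite function $u$, and $\rho_j$ converges in $L^1$.

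Apply Lemma \ref{lem:torsion} with $\xi=\xi_k$. Where $\xi_k\zeta_N\neq0$, we have $\rho_j|T^0|_{A_j}^2\leq C_{R,k,N}(\chi_j^2+|\pa\chi_j|^2)$, and this tends to zero in $L^1$. Using Proposition \ref{prop:key}, we find
\[
\limsup_j\int\xi_k^2\zeta_N^2\rho_j\big(|T(A_j)|_{A_j}^2+|\pa u_j|_{A_j}^2\big)\leq\frac{C_R}{k^2}+\frac{C_{R,k}}N .
\]
Let $N\to\infty$ and then $k\to\infty$. It follows that $T(A_j)\to0$ and $\pa u_j\to0$ in measure.

Let $f\in C_c^\infty(\R)$. The forms $\xi_k(S_j)\pa u_j$ are bounded in $L^2$, so they tend to zero in $L^1$. Since $\rho_j$ is bounded below where $f(u_j)\neq0$,
\[
\int|f(u_j)|\,|\pa\xi_k(S_j)|\leq C_{R,f}\Big(\int\rho_j|\pa\xi_k(S_j)|_{A_j}^2\Big)^{1/2}\Big(\int S_j\Big)^{1/2}\leq\frac{C_{R,f,S_0}}k .
\]
Thus the total variation of $\xi_k(S)f(u)$ tends to zero as $k\to\infty$, and $f(u)$ is constant. As $f$ is arbitrary, $u$ is constant. This proves (a), and (b) follows from Fatou's lemma.

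We return to the inequality of Proposition \ref{prop:key}. Its last term tends to zero, because $\int_{\{S_j<L_j/2\}}c\rho_j|\pa u_j|^2$ is bounded, $\pa u_j\to0$ in measure, and the $\rho_j$ are uniformly integrable. Moreover, $|c(S_j)\Delta\log w_j|\leq R$, and $(c(S_j)-\varphi)\Delta\log w_j\to0$ uniformly. Passing to a subsequence for which $E$ is defined, we get from (a)
\begin{equation}\label{eq:E}
\limsup_j\int_{\{S_j<L_j/2\}}\rho_j\frac{|\pa r_j|_{A_j}^2}{r_j^2}\leq4V^{-p}E .
\end{equation}
In particular, $E\geq0$.

Now write $\pa(\xi_kA_j)=\xi_k\pa A_j+\pa\xi_k\wedge A_j$. The first term is bounded in $L^2$ and tends to zero in measure, hence in $L^1$. For the second, note that every $(1,0)$-form $a$ satisfies
\[
|a\wedge A|^2\leq C_n\sum_{i\neq\ell}|a_i|^2\lambda_\ell^2\leq C_n|a|_A^2\,S\det(A+h).
\]
Therefore
\[
\int|\pa\xi_k\wedge A_j|\leq\frac Ck\Big(\int_{\{S_j<L_j/2\}}\rho_j\frac{|\pa r_j|_{A_j}^2}{r_j^2}\Big)^{1/2}
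\Big(\int_{\{\log r_j\leq2k\}}\frac{S_j\det(A_j+h)}{\rho_j}\Big)^{1/2}.
\]
For fixed $k$, the last integrand is uniformly bounded on its domain. So (c) follows from (a) and \eqref{eq:E}.
\end{proof}

\begin{lemma}\label{lem:volume}
There is a constant $C_2$, independent of $w_0$, $S_0$, $\eps$ and the type, such that every limit in Proposition \ref{prop:limit} satisfies $\int\det(A+h)\leq C_2$.
\end{lemma}

\begin{proof}
Let $w$ and $w'$ be smooth positive functions of integral one, with $\|w'/w-1\|_\infty\leq1$. Apply Proposition \ref{prop:limit} to the type (I) density $w$. By Proposition \ref{prop:max}(d), we have $m(w)=V^{-p}$ and
\[
m(w')\leq V^{-p}\int(w'/w)^{p+1}w\leq m(w)\big(1+C\|w'/w-1\|_\infty^2\big).
\]
So $\log m$ has zero derivative along segments of such densities, and $m$ takes the same value $m_0>0$ on all of them.

Now let $A$ be any limit, and put $B=(A+h)/2$. Proposition \ref{prop:max}(d) and bounded convergence give $J_w(B)\geq m_0$ for every smooth positive $w$ of integral one. By approximation, this remains true for $w=a^{-1}\min\{\det B,N\}$, where $a=\int\min\{\det B,N\}$. For this $w$ we have $J_w(B)\leq a^{-p}$. Hence $a\leq m_0^{-1/p}$, and we let $N\to\infty$.
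\end{proof}

\section{Proof of the main theorem}

\begin{proposition}\label{prop:closed}
Let $Z=(Z^{i\bar j})$ be smooth and positive definite. Then there is a closed positive $(1,1)$-current $P$ with $\int\tr P\leq\Lambda$ and $\int Z\cdot P\geq\frac1{2n}\int\tr Z$.
\end{proposition}

\begin{proof}
Normalize $Z$ so that $w_0=\tr Z$ has integral one, and use densities of type (II). The function $v=v_j$ is nonnegative, and
\[
e^v-\eps\Delta e^v\leq e^v(1-\eps\Delta v)\leq e^{v-\eps\Delta v}=\frac1{S_0c(S_j)}.
\]
Hence $\int e^v\leq(1+\Lambda/S_0)/(1-1/\log S_0)$. Since $\int w_j\leq1+\max w_0\int(e^v-1)$, we can fix $S_0$ so large that $\int w_j\leq2$ for all $j$ and $\eps$. Below, $C'$ denotes positive constants which may depend on $w_0$ and $S_0$, but not on $\eps$ or $k$.

Put $s_j=\eps\Delta v_j=\log(S_0c(S_j)w_j/w_0)$. Then
\[
\int c(S_j)w_j\Delta\log w_j=\int c(S_j)w_j\Delta\log w_0+\frac1{S_0}\int w_0\Delta v_j+\frac1{\eps S_0}\int w_0\,s_j(e^{s_j}-1).
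\]
The first term on the right is bounded in absolute value by $C'$. So is the second, as one sees by integrating by parts twice and using $0\leq v_j\leq e^{v_j}$.

Let $(A,w)$ be a limit as in Proposition \ref{prop:limit}, and put $s=\log(S_0c(S)w/w_0)$. By Fatou's lemma,
\[
0\leq E\leq C'-\frac1{C'\eps}\int s(e^s-1).
\]
Thus $E\leq C'$, and the set $\{s<-1\}$ has measure at most $C'\eps$. Outside this set, $S/w\leq S_0e^{-s}/w_0\leq C'$. On $\{\log r\leq2k\}$, the function $S\det(A+h)/w$ is bounded independently of $\eps$, because $w\geq w_0$. By Lemma \ref{lem:volume}, we can therefore choose $\eps=\eps_k$ so small that
\[
\int_{\{\log r\leq2k\}}\frac Sw\det(A+h)\leq C'.
\]

For this choice put $P_k=\xi_k(S)A$. By Proposition \ref{prop:limit}, $\int\tr P_k\leq\Lambda$, and $\pa P_k$ has mass at most $C'/k$. So a subsequence converges weakly to a closed positive current $P$ with $\int\tr P\leq\Lambda$.

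Finally, $Z\cdot A\geq w_0/\tr A^{-1}$ and $\int w_0\tr A^{-1}\leq n\int w\leq2n$. The Cauchy--Schwarz inequality gives
\[
\int Z\cdot P_k\geq\frac1{2n}\Big(\int_{\{\log r\leq k\}}w_0\Big)^2 .
\]
Since $\int S\leq S_0+\Lambda$, the right side tends to $1/(2n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Demailly and P\u aun \cite[Theorem 3.4]{DP}, $M$ is in class $\mathcal C$ if and only if it carries a K\"ahler current. Such manifolds are balanced \cite{AB}. Hence (1) implies (2), and clearly (2) implies (3).

Assume (3). The set $\mathcal K$ of closed positive $(1,1)$-currents with $\int\tr P\leq\Lambda$ is convex and weakly compact. Suppose it does not meet the closed convex set $\{P\geq h/(2n)\}$. The Hahn--Banach theorem then gives a smooth $Z$ with
\[
\max_{P\in\mathcal K}\int Z\cdot P<\inf_{P\geq h/(2n)}\int Z\cdot P .
\]
This forces $Z\geq0$, so the right side equals $\frac1{2n}\int\tr Z$. The strict inequality survives a small perturbation that makes $Z$ positive definite, which contradicts Proposition \ref{prop:closed}. So $M$ carries a K\"ahler current $P$, and (1) holds.

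For the last assertion we argue as in \cite{Toma}, with the help of two known theorems.
\begin{itemize}
\item If an Aeppli class contains a positive pluriclosed $(1,1)$-current, then so does its pullback under any proper modification of complex manifolds \cite{AB}.
\item A real $(1,1)$-class on a compact K\"ahler manifold is pseudoeffective if its pullback to every K\"ahler modification has nonnegative intersection with all products of $n-1$ K\"ahler classes. This duality was conjectured in \cite{BDPP} and proved by Tosatti \cite{Tosatti}.
\end{itemize}
Let $\Theta$ be an SKT current. Since $M$ satisfies the $\pa\pb$-lemma \cite{DGMS}, the Aeppli class of $\Theta$ contains a smooth closed real form $\alpha$. Let $\alpha_1$ be a smooth real form in the Bott--Chern class of $P$, and choose $t>0$ with $\Theta-t\alpha_1\geq0$. By the two theorems, the pullback of $\alpha-t\alpha_1$ to a K\"ahler modification of $M$ is cohomologous to a closed positive current. Push this current forward and add $tP$. The result is a K\"ahler current in the class of $\alpha$.
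\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mass}]
Let $\mathcal S$ be the affine space of smooth real forms in $\omega_0^{n-1}+\operatorname{Im}\pa\pb$. By \cite{Mic}, its strictly positive elements are exactly the forms $\omega^{n-1}$ in the statement. If $M$ is in class $\mathcal C$, choose a K\"ahler current $P\geq\omega_0$. Then $\int\omega_0\wedge\omega^{n-1}\leq P(\omega^{n-1})=P(\omega_0^{n-1})$.

Conversely, let $a>0$ be a bound for these integrals. Let $\mathcal U$ be the open convex set of continuous strictly positive $(n-1,n-1)$-forms $\Omega$ with $\int\omega_0\wedge\Omega>a$. It does not meet $\mathcal S$. By the Hahn--Banach theorem, there is a real $(1,1)$-current $\Theta$ which is constant on $\mathcal S$ and satisfies $\Theta(\Omega)>\Theta(\omega_0^{n-1})$ on $\mathcal U$. In particular, $\Theta\neq0$ and $\pa\pb\Theta=0$.

Since $\mathcal U$ is stable under adding positive forms, $\Theta\geq0$. Hence $\Theta(\omega_0^{n-1})>0$. Rescaling $\Omega$ now gives $\Theta\geq a^{-1}\Theta(\omega_0^{n-1})\,\omega_0$. Thus $\Theta$ is an SKT current, and Theorem \ref{thm:main} applies.
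\end{proof}

\end{document}
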